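\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\title{Holomorphic Anosov diffeomorphisms of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact complex manifold which is homotopy equivalent to a torus and carries a holomorphic Anosov diffeomorphism, of any codimension, is a complex torus, and that the diffeomorphism is linear. This answers a question of Zhang. We deduce Ghys's conjecture for all holomorphic Anosov diffeomorphisms that are conformal on one of their two invariant distributions, which extends Zhang's codimension-one theorem.
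\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $M$ be a closed connected Riemannian manifold. A diffeomorphism $f$ of $M$ is \emph{Anosov} when $TM$ is the direct sum of two continuous $Df$-invariant subbundles $E^s$ and $E^u$ such that, for some $C>0$ and $0<\theta<1$,
\[
 \|Df^n|_{E^s}\|\le C\theta^n,\qquad \|Df^{-n}|_{E^u}\|\le C\theta^n\qquad(n\ge0).
\]
On a torus, or more generally on an infra-nilmanifold, such a map is topologically conjugate to an affine one, by the work of Franks and Manning \cite{franks,manning}. For a typical smooth $f$ the conjugacy is not a diffeomorphism. Ghys \cite{ghys} conjectured that this flexibility disappears when $f$ preserves a complex structure.

\begin{quote}\itshape
Up to biholomorphic conjugacy, the only holomorphic Anosov diffeomorphisms are affine automorphisms of complex infra-nilmanifolds.
\end{quote}

The case of surfaces is due to Ghys \cite[Theorem~A]{ghys}. Cantat \cite{cantat} treated projective manifolds when $E^s$ and $E^u$ are holomorphic, or when one of them is a line bundle. Recently Zhang \cite[Theorem~A]{zhang} settled the codimension-one case on every compact complex manifold: if $E^s$ or $E^u$ has complex dimension one, then the manifold is a complex torus and $f$ is linear. In higher codimension, Zhang obtained the same conclusion on manifolds homeomorphic to a torus under either of two regularity assumptions: that $E^s$ and $E^u$ are both holomorphic \cite[Theorem~1.2]{zhang}, or that the conjugacy is bi-Lipschitz \cite{zhang_lip}. He also classified holomorphic expanding maps \cite{zhang_exp}.

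Without such assumptions, the conjecture was open even on tori. For $d\ge3$ the real torus $\T^{2d}$ has non-K\"ahler complex structures \cite{sommese}, and for $d\ge5$ some of these admit holomorphic partially hyperbolic diffeomorphisms \cite{xz}. Zhang \cite[Section~1.1]{zhang} asked whether a nonstandard complex structure on $\T^{2d}$ can admit a holomorphic Anosov diffeomorphism. We show that it cannot.

\begin{mainthm}\label{thm:A}
Let $f$ be a holomorphic Anosov diffeomorphism of a compact connected complex manifold $X$. If $X$ is homotopy equivalent to a torus, then $f$ is biholomorphically conjugate to a hyperbolic automorphism of a complex torus. If a finite cover of $X$ is homotopy equivalent to a torus, then $X$ is the quotient of a complex torus by a finite group acting freely, and $f$ lifts to an affine automorphism of that torus.
\end{mainthm}

Nothing is assumed about the dimensions or the regularity of $E^s$ and $E^u$, or about the eigenvalues of the linear model. Our second result has no topological hypothesis. We say that $f$ is \emph{conformal on $E^s$} if $Df|_{E^s}$ is conformal for some continuous Riemannian metric on $E^s$.

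\begin{mainthm}\label{thm:B}
Let $f$ be a holomorphic Anosov diffeomorphism of a compact connected complex manifold $X$. If $f$ is conformal on $E^s$ or on $E^u$, then $X$ is the quotient of a complex torus by a finite group acting freely, and $f$ lifts to an affine automorphism of that torus.
\end{mainthm}

The hypothesis is automatic in codimension one, so Theorem~\ref{thm:B} extends the main theorem of \cite{zhang}. The finite group is trivial in codimension one, but cannot be omitted in general; see Section~\ref{sec:example}. For transitive $f$, it is enough to assume uniform quasiconformality on $E^s$, since this implies conformality by a theorem of Sadovskaya \cite{sadovskaya}. For comparison, the smooth global rigidity theorem of Kalinin and Sadovskaya \cite{ks} assumes uniform quasiconformality on both distributions.

\subsection{Strategy of the proof}\label{sec:strategy}
Put $d=\dim_\C X$, and suppose first that $X$ is homeomorphic to a torus. The Franks--Manning theorem, which holds for any smooth structure on the torus (see \cite{fks}), conjugates $f$ to a hyperbolic automorphism $A$ of a real torus $\T=V/\Gamma$. We use the conjugacy to identify $X$ with $\T$ and $f$ with $A$. Thus $V$ is both a real vector space and a complex manifold, and a priori the two structures share only their topology. We must prove that the complex structure is linear.

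Let $V=V^s\oplus V^u$ be the splitting of $A$. The cosets of $V^s$ and $V^u$ are the lifted stable and unstable leaves, and they are complex submanifolds of $V$. For $x\in V$, let $L_x$ be the space $V^u$ with the complex structure pulled back by $e\mapsto x+e$. It depends only on the image of $x$ in $\T$.

\subsubsection*{The structure of the leaves}
Call a linear subspace $W\subset V^u$ \emph{admissible} if, for every $x$, the space $V^u/W$ has a complex structure $L_x/W$ for which $L_x\to L_x/W$ is a holomorphic submersion. This structure is unique, because a function is holomorphic on it exactly when its pullback to $L_x$ is holomorphic.

\begin{theorem}\label{thm:leaves}
There are $A$-invariant admissible subspaces $0=W_0\subset W_1\subset\dots\subset W_l=V^u$, and linear complex structures on the spaces $F_j=W_{j+1}/W_j$, such that the translation action
\[
 F_j\times (L_x/W_j)\longrightarrow L_x/W_j
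\]
is holomorphic for all $x$ and $j$.
\end{theorem}

The idea is to regard $L_x$ as a quasi-periodic complex structure on $V^u$ and to homogenize it. A holomorphic volume form $\sigma$ on a leaf is closed, and $\sigma\wedge\ol\sigma$ has a sign. By the div--curl lemma of Murat and Tartar, this sign survives averaging at large scales. The averaged form gives a Cauchy--Riemann equation with constant coefficients, and the dynamics carries this equation back to unit scale along the slowest direction of $A$. We then divide by that direction and repeat. We borrow two-scale limits from Nguetseng and Allaire \cite{allaire}, and the argument is in the spirit of the Liouville theorem of Avellaneda and Lin \cite{al}. Working from slow directions to fast ones is familiar in smooth rigidity; see \cite{gogolev}.

\subsubsection*{Holomorphic conjugacy}
Theorem~\ref{thm:leaves} presents each leaf as a tower of principal bundles, but does not say that the holomorphic sections of these bundles are smooth in linear coordinates. A difficulty of this kind underlies de la Llave's examples of non-smooth conjugacies \cite{llave}. To overcome it we use the complex structure transverse to the leaves. The $\bar\partial$-derivatives of the sections turn out to be bounded holomorphic functions of a stable parameter, and hence are constant. This leads to the following result.

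\begin{theorem}\label{thm:linear}
The complex structure of $V$ is linear.
\end{theorem}

Theorem~\ref{thm:A} follows. Indeed, the case $d=2$ is Ghys's theorem, so let $d\ge3$. A closed manifold of dimension at least five that is homotopy equivalent to a torus is homeomorphic to it \cite{hw}, and Theorem~\ref{thm:linear} gives the first assertion. For the second, apply the first to the cover defined by a characteristic free abelian subgroup of finite index in $\pi_1(X)$. This cover is Galois, and $f$ lifts to it.

\subsubsection*{Topology in the conformal case}
The remaining ingredient of Theorem~\ref{thm:B} is topological.

\begin{theorem}\label{thm:topo}
Let $f$ be a holomorphic Anosov diffeomorphism of a compact connected complex manifold $X$. If $\dim_\C E^s\ge2$ and $f$ is conformal on $E^s$, then a finite cover of $X$ is homotopy equivalent to a torus.
\end{theorem}

When $\dim_\C E^s=1$, the manifold $X$ is homeomorphic to a torus by \cite[Theorem~1.1]{zhang}; this is the only result of \cite{zhang} on which our proofs depend. After replacing $f$ by $f^{-1}$ if needed, Theorem~\ref{thm:B} follows from these two statements and Theorem~\ref{thm:A}.

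\subsection{Obstructions on nilmanifolds}
We do not prove Ghys's conjecture on general nilmanifolds. Commutativity enters the argument twice. The proof of Theorem~\ref{thm:leaves} uses that all translation-invariant forms on $V^u$ are closed, which fails on a nonabelian group. The proof of Theorem~\ref{thm:linear} uses that stable holonomy is a translation in linear coordinates, and concludes that it is holomorphic. That conclusion is false for the nilmanifold automorphism of \cite[Section~5]{zhang}.

\subsection{Structure of the paper}
Theorems~\ref{thm:leaves}, \ref{thm:linear} and~\ref{thm:topo} are proved in Sections~\ref{sec:leaves}, \ref{sec:linear} and~\ref{sec:topo}, respectively. Section~\ref{sec:example} shows that the finite group in Theorem~\ref{thm:B} can be nontrivial.

\section{Proof of Theorem~\ref{thm:leaves}}\label{sec:leaves}
We keep the notation of Section~\ref{sec:strategy} and put $m=\dim_\C E^u$. Fix a Hermitian metric on $X$ and a Euclidean norm on $V$. Write $B_R$ for the ball of radius $R$ about $0$ in $V^u$, $de$ for Lebesgue measure on $V^u$, and $dx$ for the Haar probability measure on $\T$. For $v\in V^u$, the maps
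\[
 L_{x+v}\to L_x,\quad e\mapsto e+v,\qquad\text{and}\qquad A\colon L_x\to L_{Ax}
\]
are biholomorphic.

Since $A$ is hyperbolic, $V^u$ and $V^s$ have dense images in $\T$. Thus $V^u$ acts ergodically on $\T$, and every nontrivial character of $\T$ is nontrivial on $V^u$. We shall also use two standard facts of complex analysis. A continuous, separately holomorphic map is holomorphic (Osgood's lemma). The quotient by a free and proper holomorphic action of a complex Lie group is a complex manifold, and the quotient map is a holomorphic principal bundle.

\subsection{Holomorphic volume forms on the leaves}
Let $K=\Lambda^m_\C(E^u)^*$. It is a continuous Hermitian line bundle over $\T$.

\begin{lemma}\label{lem:transport}
There is a continuous action of $V^u$ on $K$ by linear isomorphisms $P_v\colon K_x\to K_{x+v}$ with the following property. For $\kappa\in K_x$, the $m$-form $\sigma_\kappa(e)=P_e\kappa$ is holomorphic on $L_x$, and $A^*\sigma_\kappa=\sigma_{f^*\kappa}$.
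\end{lemma}

\begin{proof}
Cover $X$ by finitely many open sets $O_i$, each with a holomorphic $m$-form $\omega_i$ that is defined near $\ol{O_i}$ and nowhere zero on $E^u$. Fix a small $r>0$. Given $x$, choose indices $i_n$ such that $O_{i_n}$ contains the $r$-ball about $f^{-n}x$. Let $\sigma^{(n)}$ be the constant multiple of $(f^{-n})^*\omega_{i_n}|_{W^u(x)}$ that equals $\kappa$ at $x$. On any compact part of the leaf it is defined for large $n$, and
\[
 \sigma^{(n+1)}(y)=\frac{h_n(f^{-n}y)}{h_n(f^{-n}x)}\,\sigma^{(n)}(y),
 \qquad h_n=\frac{(f^{-1})^*\omega_{i_{n+1}}|_{E^u}}{\omega_{i_n}|_{E^u}}.
\]
The functions $h_n$ are holomorphic on unstable discs of a fixed size about $f^{-n}x$, and are uniformly bounded away from $0$ and $\infty$. Hence the ratio above is $1+O(\theta^n)$, uniformly in $x$ and for $y-x$ in a compact subset of $V^u$. So $\sigma^{(n)}$ converges to a holomorphic form $\sigma_\kappa$, which has no zeros if $\kappa\neq0$.

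The same estimate shows that the limit depends neither on $r$ nor on the indices. For large $n$, indices chosen for $x$ also serve for any other point of its leaf and, after a shift, for $fx$. This gives the group law and the equivariance. Finally, any finite number of the indices can be chosen locally constant in $x$, so continuity follows from uniform convergence.
\end{proof}

To read these forms in linear coordinates, we smooth the identity map $V^u\to L_x$.

\begin{lemma}\label{lem:smoothing}
There is a continuous map $q\colon\T\to B_1$ such that $Q_x(e)=e+q(x+e)$ is a smooth map from the vector space $V^u$ to $L_x$, and $D_0Q_x\colon V^u\to E^u_{x+q(x)}$ depends continuously on $x$.
\end{lemma}

\begin{proof}
Take a smooth embedding $j\colon X\to\R^N$ and mollifiers $\rho_\varepsilon$ on $V^u$, and put $j_\varepsilon(x)=\int j(x+e)\rho_\varepsilon(e)\,de$. The map $j_\varepsilon$ has continuous derivatives of all orders in the linear directions of $V^u$, and $j_\varepsilon\to j$ uniformly.

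The local unstable manifolds $W^u_r(x)$ form a continuous family of smooth discs. If $r$ is small and $\varepsilon$ is small enough in terms of $r$, then $j_\varepsilon(x)$ has a unique nearest point $j(x+q(x))$ on $j(W^u_r(x))$, with $q(x)$ small. The nearest-point projection is smooth, and it varies continuously with the disc, together with its derivative. Moving the center of the disc slightly within its leaf does not change this projection near $j(x)$. The lemma follows.
\end{proof}

Define $\Theta\colon K\to\Lambda^m(V^u)^*\otimes\C$ by $\Theta(\kappa)=(Q_x^*\sigma_\kappa)(0)$ for $\kappa\in K_x$. This map is continuous and linear on fibers. Since $Q_x(e+e')=e+Q_{x+e}(e')$, we have
\[
 (Q_x^*\sigma_\kappa)(e)=\Theta(P_e\kappa).
\]
Holomorphic forms of top degree are closed. Therefore, if $g$ is holomorphic on an open set $\Omega\subset L_x$, then
\begin{equation}\label{eq:closed}
 e\longmapsto g(Q_xe)\,\Theta(P_e\kappa)\quad\text{is a closed $m$-form on }Q_x^{-1}(\Omega)\subset V^u.
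\end{equation}

We use the div--curl lemma in the following form \cite{rrt}. If two sequences of closed forms $\alpha_n,\alpha_n'$ on a Euclidean ball converge weakly in $L^2$ to $\alpha,\alpha'$, then $\alpha_n\wedge\alpha_n'\to\alpha\wedge\alpha'$ in the sense of distributions.

Call a measurable section $s$ of $K$ \emph{invariant} if, for each $v\in V^u$, we have $s(x+v)=P_vs(x)$ for almost every $x$.

\begin{lemma}\label{lem:mean}
There is an invariant section $s\in L^2(\T,K)$ such that $\Sigma=\int_\T\Theta(s(x))\,dx$ satisfies $\Sigma\wedge\ol\Sigma\ne0$.
\end{lemma}

\begin{proof}
Take a nonzero $\kappa\in K_0$, put $\sigma=\sigma_\kappa$, and regard the volume form $\nu=i^{m^2}\sigma\wedge\ol\sigma$ of $L_0$ as a positive measure on $V^u$. Since $0$ is fixed, $A^*\sigma=c\sigma$ for some $c\ne0$. Hence $\nu(A^nB_1)=|c|^{2n}\nu(B_1)$, and $\nu(B_R)$ grows at most polynomially. It follows that there are $R_n\to\infty$ with $\nu(B_{4R_n})\le C\nu(B_{R_n})$. Let $\sigma_n$ be a multiple of $\sigma$ whose volume form $\nu_n$ satisfies $\nu_n(B_{R_n})=R_n^{2m}$. The continuity of $P$ and the compactness of $\T$ give $|\sigma_n(e)|^2\le C\nu_n(e+B_1)$. Integrating over $B_{3R_n}$, we obtain
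\begin{equation}\label{eq:L2}
 \int_{B_3}|\sigma_n(R_ne)|^2\,de\le C.
\end{equation}

For $\chi\in C_c(B_3)$ and a continuous section $\psi$ of $K^*$ over $\T$, set
\[
 I_n(\chi,\psi)=\int\chi(e)\,\langle\psi,\sigma_n\rangle(R_ne)\,de.
\]
If $h$ is continuous on $\T$, then $\int|\chi(e)|^2h(R_ne)\,de\to\|\chi\|_2^2\int h\,dx$; for characters this is the Riemann--Lebesgue lemma. So \eqref{eq:L2} gives
\[
 |I_n(\chi,\psi)|\le C\|\chi\|_2\|\psi\|_\infty,\qquad
 \limsup_n|I_n(\chi,\psi)|\le C\|\chi\|_2\|\psi\|_2.
\]
After passing to a subsequence, we have $I_n(\chi,\psi)\to\int\langle\psi,s_\chi\rangle\,dx$ for all $\chi$ and $\psi$, where $s_\chi\in L^2(\T,K)$ is linear in $\chi$ and $\|s_\chi\|_2\le C\|\chi\|_2$.

Put $\psi^v(x)=\psi(x+v)\circ P_v$. Then $I_n(\chi,\psi^v)=I_n(\chi(\cdot-v/R_n),\psi)$, which has the same limit as $I_n(\chi,\psi)$. This says that $s_\chi$ is invariant. By ergodicity, the invariant sections form a space of dimension at most one. Hence $s_\chi=(\int\chi a\,de)\,s$ for some $a\in L^2(B_3)$ and some invariant $s\in L^2(\T,K)$, which at this stage might be zero.

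By \eqref{eq:closed} and \eqref{eq:L2}, the forms $\alpha_n(e)=\Theta(\sigma_n(R_ne))$ are closed and bounded in $L^2(B_3)$. Taking for $\psi$ the components of $\Theta$, we see that they converge weakly to $a\Sigma$. The div--curl lemma gives
\begin{equation}\label{eq:divcurl}
 \alpha_n\wedge\ol{\alpha_n}\longrightarrow|a|^2\,\Sigma\wedge\ol\Sigma
 \quad\text{in the sense of distributions.}
\end{equation}

It remains to see that this limit is nonzero. Give $V^u$ the orientation of $L_0$. The map $Q_0$ is properly homotopic to the identity, so it has degree one. Let $\chi\in C_c^\infty(B_2)$ be nonnegative and equal to $1$ on $B_1$, and put $\chi_n=\chi(\cdot/R_n)$. Then
\[
 \int_{V^u}(\chi_n\circ Q_0)\,Q_0^*\nu_n=\int_{L_0}\chi_n\,\nu_n\ge R_n^{2m}.
\]
The function $\chi_n\circ Q_0-\chi_n$ is $O(1/R_n)$ and is supported in $B_{3R_n}$. Rescaling and using \eqref{eq:L2}, we get
\[
 \int\chi\; i^{m^2}\alpha_n\wedge\ol{\alpha_n}\ge1-O(1/R_n).
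\]
With \eqref{eq:divcurl}, this proves $\Sigma\wedge\ol\Sigma\ne0$.
\end{proof}

\subsection{Slices}
Let $W\subset V^u$ be admissible, of real dimension $2r$. Its cosets are complex submanifolds of $V$. Put $H=V^u/W$, let $p\colon V^u\to H$ be the projection, and let $\iota\colon H\to V^u$ be a linear section of $p$.

\begin{lemma}\label{lem:slice}
Let $\pi$ be a holomorphic map from a neighborhood of $x_0$ in $V$ to $\C^r$. Assume that $\pi(x_0)=0$ and that $\pi|_{x_0+W}$ is a local biholomorphism at $x_0$. For every sufficiently small ball $B\subset W$ about $0$, there is a neighborhood $O$ of $x_0$ with the following properties.
\begin{enumerate}
\item For $z\in O$, the map $\pi|_{z+B}$ has exactly one zero $z+w(z)$. This zero is nondegenerate, and $w\colon O\to B$ is continuous.
\item For every $x$, the map $e\mapsto\iota e+w(x+\iota e)$ is a holomorphic section of $L_x\to L_x/W$ wherever it is defined.
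\end{enumerate}
\end{lemma}

\begin{proof}
Take $B$ so small that $x_0+\ol B$ lies in a holomorphic chart of $V$ and $\pi$ is injective on it. For $z$ near $x_0$, the map $w\mapsto\pi(z+w)$ has no zero on $\partial B$ and has topological degree $\pm1$ over $0$. The zeros of $\pi|_{z+B}$ form a compact analytic subset of a chart, so they are finite in number. For the complex orientation of $z+B$, each has positive local degree, and this degree is one only at a nondegenerate zero. Hence there is a single zero, and it is nondegenerate. Uniqueness implies continuity.

By nondegeneracy, near $z+w(z)$ the zero set of $\pi$ in the unstable leaf is a complex submanifold transverse to $z+W$. It is therefore the image of a local holomorphic section. This proves (2).
\end{proof}

\begin{lemma}\label{lem:charts}
Let $x_0\in\T$ and $e_0\in H$.
\begin{enumerate}
\item There are neighborhoods $O$ of $x_0$ and $D$ of $e_0$, and a bounded, uniformly continuous map $(x,e)\mapsto\zeta_x(e)$ on $O\times D$, such that each $\zeta_x\colon D\to\C^{m-r}$ is a holomorphic chart of $L_x/W$.
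\item Let $x_n\to x_0$, and let $g_n\to g$ locally uniformly on an open subset of $H$. If each $g_n$ is holomorphic for $L_{x_n}/W$, then $g$ is holomorphic for $L_{x_0}/W$.
\end{enumerate}
\end{lemma}

\begin{proof}
After moving $x_0$ along its leaf, we may take $e_0=0$. Choose $\pi$ as in Lemma~\ref{lem:slice}, and a holomorphic map $\pi'$ to $\C^{m-r}$ such that $(\pi,\pi')$ restricts to a chart on the unstable plaque of $x_0$, hence on all nearby small plaques. Set
\[
 \zeta_x(e)=\pi'\bigl(x+\iota e+w(x+\iota e)\bigr).
\]
This map is holomorphic and injective, so it is a chart. Shrinking $O$ and $D$ gives (1).

For (2), the stability of the degree shows that each compact subset of $\zeta_{x_0}(D)$ is eventually contained in $\zeta_{x_n}(D)$, and that $\zeta_{x_n}^{-1}\to\zeta_{x_0}^{-1}$ uniformly on it. Thus $g\circ\zeta_{x_0}^{-1}$ is a locally uniform limit of holomorphic functions.
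\end{proof}

\subsection{The slowest direction}
Assume now that the admissible subspace $W$ is $A$-invariant and different from $V^u$. Write $A_H$ for the induced map of $H$, and put $\varepsilon_n=\|A_H^{-n}\|$. Along a subsequence, which we fix, $\varepsilon_n^{-1}A_H^{-n}$ converges to a nonzero endomorphism $M$ of $H$. Since $M$ commutes with $A_H$, the subspace
\[
 F=M(H)
\]
is nonzero and $A_H$-invariant.

\begin{lemma}\label{lem:orbits}
There is a linear complex structure on $F$ such that $v\mapsto e+v$ is a holomorphic map $F\to L_x/W$ for all $x\in\T$ and $e\in H$.
\end{lemma}

\begin{proof}
Let $s$ and $\Sigma$ be given by Lemma~\ref{lem:mean}. For a constant complex-valued $(m-1)$-form $\beta$ on $V^u$, define $Y\in L^2(\T,V^u\otimes\C)$ by
\[
 \ell\wedge\Theta(s(y))\wedge\beta=\ell(Y(y))\,de\qquad\text{for all }\ell\in(V^u)^*.
\]
Its mean $k=\int Y\,dx$ satisfies $\ell\wedge\Sigma\wedge\beta=\ell(k)\,de$. As $\beta$ varies, these means form a complex subspace $\mathfrak k$. If a nonzero real covector $\ell$ vanished on $\mathfrak k$, we would have $\ell\wedge\Sigma=0$. Then $\ell$ would divide both $\Sigma$ and $\ol\Sigma$, contrary to $\Sigma\wedge\ol\Sigma\ne0$. Hence $\mathfrak k+\ol{\mathfrak k}=V^u\otimes\C$, and the subspace $\mathfrak f=Mp(\mathfrak k)$ satisfies
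\begin{equation}\label{eq:span}
 \mathfrak f+\ol{\mathfrak f}=F\otimes\C.
\end{equation}

Let $\zeta_x\colon D\to\C^{m-r}$, $x\in O$, be as in Lemma~\ref{lem:charts}. We claim that, in the sense of distributions on the open subset $D$ of the vector space $H$,
\begin{equation}\label{eq:CR}
 \partial_\eta\zeta_x=0\qquad\text{for all }\eta\in\mathfrak f,\ x\in O.
\end{equation}
Fix $\beta$, with the corresponding $Y$ and $k$. By Fubini's theorem, almost every $y$ satisfies $s(y+e)=P_es(y)$ for almost every $e$. For such $y$, \eqref{eq:closed} and Stokes' theorem give
\begin{equation}\label{eq:stokes}
 \int_{V^u}g(Q_ye)\,d\phi_e\bigl(Y(y+e)\bigr)\,de=0
\end{equation}
whenever $g$ is holomorphic on $\Omega\subset L_y$ and $\phi\in C_c^\infty(Q_y^{-1}\Omega)$.

Define linear automorphisms of $V^u=\iota H\oplus W$ by $T_n(\iota e+w)=\iota A_H^ne+\varepsilon_n^{-2}w$. Then
\[
 pT_n=A_H^np,\qquad \|T_n^{-1}\|\to0,\qquad \varepsilon_n^{-1}T_n^{-1}\to\iota Mp.
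\]
Let $\chi\in C_c^\infty(p^{-1}D)$. For large $n$ and almost every $x\in O$, we can apply \eqref{eq:stokes} with
\[
 y=A^nx,\qquad g=\zeta_x\circ A_H^{-n}\circ p,\qquad \phi=\chi\circ T_n^{-1}.
\]
After substituting $T_ne$ for $e$, it reads
\begin{equation}\label{eq:rescaled}
 \int\zeta_x\bigl(pe+A_H^{-n}p\,q(A^nx+T_ne)\bigr)\;
 d\chi_e\bigl(\varepsilon_n^{-1}T_n^{-1}Y(A^nx+T_ne)\bigr)\,de=0.
\end{equation}

We pass to the limit in $L^2(O)$. Since $A$ preserves $dx$, the functions $x\mapsto Y(A^nx+T_ne)$ have $L^2$-norm at most $\|Y\|_2$. So, with an error tending to zero, we may replace the first factor in \eqref{eq:rescaled} by $\zeta_x(pe)$, and $\varepsilon_n^{-1}T_n^{-1}$ by $\iota Mp$. Next, let $G(x,e)$ be bounded, continuous, and zero for $e$ outside a compact set. For every $h\in L^2(\T)$,
\[
 \int G(x,e)\,h(A^nx+T_ne)\,de\longrightarrow\int G(x,e)\,de\cdot\int_\T h
 \qquad\text{in }L^2(O).
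\]
Indeed, the operators on the left are uniformly bounded, so it suffices to consider a nontrivial character $h=\exp(2\pi i\xi)$. Then $\xi|_{V^u}\ne0$, so $|\xi\circ T_n|\to\infty$, and the Riemann--Lebesgue lemma and dominated convergence apply. We conclude that
\[
 \int\zeta_x(pe)\,d\chi_e(\iota Mpk)\,de=0
\]
for almost every $x\in O$, and by continuity for every $x\in O$. Taking for $\chi$ the product of a function on $\iota H$ and a function on $W$ gives \eqref{eq:CR}.

Since $\zeta_x$ is injective, \eqref{eq:CR} shows that $\mathfrak f$ contains no nonzero real vector. Thus $\mathfrak f\cap\ol{\mathfrak f}=0$. By \eqref{eq:span}, $\mathfrak f$ is the space of $(0,1)$-vectors of a linear complex structure on $F$. The mollifications of $\zeta_x$ are holomorphic on every coset of $F$ by \eqref{eq:CR}, and hence so is their locally uniform limit $\zeta_x$.
\end{proof}

We now know that the orbits of $F$ are holomorphic. To show that its elements act holomorphically, we use functions of polynomial growth.

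\begin{lemma}\label{lem:translations}
For all $v\in F$ and $x\in\T$, the translation $\tau_v(e)=e+v$ is holomorphic on $L_x/W$.
\end{lemma}

\begin{proof}
Consider first $x=0$. The iterates of the automorphism $A_H^{-1}$ of $L_0/W$ converge locally uniformly to $0$. By Cauchy's estimates, its derivative at $0$ has spectral radius less than some $\lambda<1$. The Poincar\'e--Dulac theorem \cite[Appendix]{rr} conjugates it near $0$ to a triangular polynomial contraction of $\C^{m-r}$, whose iterates have bounded degree. The conjugacy extends by the dynamics to a biholomorphism $L_0/W\to\C^{m-r}$. Its components lie in a finite-dimensional space of functions invariant under composition with $A_H^{\pm1}$. Their suprema on $A_H^n(pB_1)$ therefore grow at most exponentially in $n$. So, for some integer $N$, these components belong to
\[
 \mathcal P=\bigl\{g\text{ holomorphic on }L_0/W:\ |g(e)|=O\bigl((1+|e|)^N\bigr)\bigr\}.
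\]

The space $\mathcal P$ is finite-dimensional. Indeed, suppose that $g\in\mathcal P$ vanishes to order $j$ at $0$. The function $g\circ A_H^n$ vanishes to the same order and is $O(\|A_H\|^{nN})$ on a fixed coordinate ball. For each $e$, the Schwarz lemma gives
\[
 |g(e)|=|(g\circ A_H^n)(A_H^{-n}e)|=O\bigl(\|A_H\|^{nN}\lambda^{nj}\bigr).
\]
Thus $g=0$ as soon as $\|A_H\|^N\lambda^j<1$.

Fix $v\in F$. For $g\in\mathcal P$, Lemma~\ref{lem:orbits} and Liouville's theorem show that $g(e+tv)$ is a polynomial in $t$ of degree at most $N$. By interpolation, its coefficients are linear combinations of the functions $g\circ\tau_{jv}$, $0\le j\le N$. Hence the spaces $\tau_{tv}^*\mathcal P$, $t\in\R$, span a finite-dimensional space $\mathcal M$ of continuous functions, all of which are $O((1+|e|)^N)$. The curve $t\mapsto\tau_{tv}^*\mathcal P$ in the Grassmannian of $\mathcal M$ has polynomial Pl\"ucker coordinates. It therefore has a limit $\mathcal P_\infty$ as $t\to+\infty$, and this limit is invariant under $\tau_v^*$.

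Choose $t_n\to+\infty$ such that $t_n\iota v\to0$ in $\T$. The elements of $\tau_{t_nv}^*\mathcal P$ are holomorphic on $L_{t_n\iota v}/W$. By Lemma~\ref{lem:charts}(2), the elements of $\mathcal P_\infty$ are holomorphic on $L_0/W$. Thus $\mathcal P_\infty\subset\mathcal P$, and the two spaces are equal because they have the same dimension. So $\tau_v^*$ preserves $\mathcal P$. Since $\mathcal P$ contains global coordinates, $\tau_v$ is holomorphic on $L_0/W$.

Translations commute, so $\tau_v$ is holomorphic on $L_y/W$ for every $y\in V^u$. Given $x\in\T$, choose $y_n\in V^u$ converging to $x$ in $\T$, and apply Lemma~\ref{lem:charts}(2) to $\zeta_{y_n}\circ\tau_v\to\zeta_x\circ\tau_v$.
\end{proof}

By Lemmas~\ref{lem:orbits} and~\ref{lem:translations} and Osgood's lemma, the action of $F$ on $L_x/W$ is holomorphic. It is free and proper, being an action by translations. Hence $p^{-1}(F)$ is admissible. This subspace is $A$-invariant and strictly contains $W$. Starting from $W_0=0$ and repeating the construction proves Theorem~\ref{thm:leaves}.

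\section{Proof of Theorem~\ref{thm:linear}}\label{sec:linear}
We need an elementary holomorphic counterpart of Journ\'e's lemma \cite{journe}.

\begin{lemma}\label{lem:separate}
A continuous function $g$ on an open subset of $V$ that is holomorphic along the stable and unstable leaves is holomorphic.
\end{lemma}

\begin{proof}
The plaques vary continuously, so Cauchy's formula shows that the derivatives of $g$ along $E^s$ and $E^u$ are continuous. Together they define a continuous field $\lambda$ of complex-linear forms on $E^s\oplus E^u$. Work in a holomorphic chart. By local product structure, a point $x'$ near $x$ is joined to $x$ by a stable arc and an unstable arc of total length $O(|x'-x|)$. Integration along these arcs gives $g(x')-g(x)=\lambda_x(x'-x)+o(|x'-x|)$.
\end{proof}

Let $W_j$ and $F_j$ be given by Theorem~\ref{thm:leaves}. Let $0=U_0\subset\dots\subset U_{l'}=V^s$ be the flag that the same theorem gives for $f^{-1}$. We prove the following statement by induction on $i$.
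\begin{quote}
$(\mathrm H_i)$ The space $V/U_i$ has a complex structure for which the projection $\varpi\colon V\to V/U_i$ is a holomorphic submersion.
\end{quote}
The case $i=0$ is trivial. Assume $(\mathrm H_i)$ for some $i<l'$. Choose a linear complement $U$ of $U_i$ in $U_{i+1}$, and give it the linear complex structure of $U_{i+1}/U_i$. The inclusion of $(x+V^s)/U_i$ in $V/U_i$ is holomorphic, so Theorem~\ref{thm:leaves} shows that
\begin{equation}\label{eq:stable}
 (u,z)\longmapsto\varpi(z+u)\quad\text{is holomorphic on }U\times(x+V^s)
\end{equation}
for every $x\in V$.

\begin{lemma}\label{lem:holonomy}
We have $L_{x+u}=L_x$ for all $x\in V$ and $u\in U$.
\end{lemma}

\begin{proof}
For $0\le a<b\le l$, let $L_x^{a,b}$ be the space $W_b/W_a$, with its complex structure as the fiber over $0$ of the holomorphic submersion $L_x/W_a\to L_x/W_b$. Let $C(a,b)$ be the assertion that
\[
 L_{x+u}^{a,b}=L_x^{a,b}\qquad\text{for all }x\in V,\ u\in U.
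\]
Theorem~\ref{thm:leaves} gives $L_x^{a,a+1}=F_a$, so $C(a,a+1)$ holds. We show that, for $a+1<b$, the assertions $C(0,a+1)$ and $C(a+1,b)$ imply $C(a,b)$. Increasing induction on $b$ and decreasing induction on $a$ then give $C(0,l)$, which is the lemma.

Fix $x$. By $C(a+1,b)$, the complex manifold $Z=L_{x+u}^{a+1,b}$ does not depend on $u$, and each $L_{x+u}^{a,b}\to Z$ is a holomorphic principal $F_a$-bundle. A linear section $\iota\colon V^u/W_{a+1}\to V^u$ identifies $W_b/W_a$ topologically with $Z\times F_a$. A local holomorphic section of $L_{x+u}^{a,b}\to Z$ is then the graph of a continuous $F_a$-valued function $\Delta$. The other holomorphic sections are obtained by adding holomorphic functions to $\Delta$. Hence the currents $\bar\partial\Delta$ patch together to an $F_a$-valued current $\beta_u$ on $Z$. If $\beta_u=\beta_0$, then the two bundles have the same holomorphic sections, and so the same complex structure. It is therefore enough to show that $\beta_u$ is independent of $u$.

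The fibers of $\varpi$ lie in stable leaves, so $\varpi$ is an immersion on each coset of $W_{a+1}$. At every point of $V$ we can thus apply Lemma~\ref{lem:slice}, with $W=W_{a+1}$ and $B\subset B_1$, to a map $\pi$ that factors holomorphically through $\varpi$. Translates of such maps by $\Gamma$ are of the same kind. By compactness of $\T$, there is $\varepsilon>0$ such that every ball of radius $2\varepsilon$ in the vector space $V$ lies in one of the resulting neighborhoods $O$.

Fix $e_0\in Z$, and let $D=\{e\in Z:|\iota(e-e_0)|<\varepsilon\}$. Given $u_0\in U$, take $\pi$ and $w\colon O\to B$ as above, with $O$ containing the $2\varepsilon$-ball about $x+u_0+\iota e_0$. For $|u-u_0|<\varepsilon$ and $e\in D$, put
\[
 \Delta_u(e)=w(x+u+\iota e)\bmod W_a\ \in F_a.
\]
This function is continuous in $(u,e)$, and $|\Delta_u|\le1$. By Lemma~\ref{lem:slice}(2), we have $\beta_u=\bar\partial\Delta_u$ on $D$.

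We claim that $\Delta_u(e)$ is holomorphic in $u$. Put $z=x+\iota e$, and consider the map $(u,w)\mapsto\pi(z+u+w)$ on an open subset of $U\times L_z^{0,a+1}$. It is holomorphic in $u$ by \eqref{eq:stable}, and holomorphic in $w$ by $C(0,a+1)$. So it is holomorphic. By Lemma~\ref{lem:slice}(1) and the implicit function theorem, $u\mapsto w(z+u)$ is a holomorphic map to $L_z^{0,a+1}$. The claim follows on composing with the holomorphic projection $L_z^{0,a+1}\to L_z^{a,a+1}=F_a$.

Let $\phi$ be a smooth test form on the complex manifold $Z$, supported in $D$. Near $u_0$, the function
\[
 u\longmapsto\langle\beta_u,\phi\rangle=-\int_Z\Delta_u\,\bar\partial\phi
\]
is holomorphic and is bounded by the total mass of $\bar\partial\phi$. Neither $D$ nor this bound depends on $u_0$. The function is therefore bounded and holomorphic on all of $U$, and so it is constant. Since the sets $D$ cover $Z$, we get $\beta_u=\beta_0$.
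\end{proof}

Fix $u\in U$. The map $z\mapsto\varpi(z+u)$ is holomorphic along stable leaves by \eqref{eq:stable}, and along unstable leaves by Lemma~\ref{lem:holonomy}. By Lemma~\ref{lem:separate} it is holomorphic. Thus translation by $u$ is holomorphic on $V/U_i$. The orbit maps are holomorphic by \eqref{eq:stable}, so $U$ acts holomorphically on $V/U_i$. The action is free and proper, and $(\mathrm H_{i+1})$ follows.

At the end of the induction, $V/V^s$ is a complex manifold and $V\to V/V^s$ is a holomorphic submersion. We finish with the density argument of \cite[Section~3]{zhang}. The lattice $\Gamma$ acts on $V/V^s$ by a dense group of biholomorphic translations. Taking limits, we see that all translations of $V/V^s$ are biholomorphic. Mollifying a holomorphic chart then produces a holomorphic chart, on a smaller domain, that is smooth in linear coordinates. Hence the identity is a smooth map from the vector space $V/V^s$ to the complex manifold $V/V^s$. It is bijective and, by equivariance, has constant rank, so it is a diffeomorphism. The complex structure of $V/V^s$ is thus a translation-invariant tensor, that is, a linear complex structure.

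The same argument for $f^{-1}$ applies to $V/V^u$. The linear isomorphism $V\to V/V^s\times V/V^u$ is then a holomorphic bijection onto a complex vector space, hence a biholomorphism. This proves Theorem~\ref{thm:linear}.

\section{Proof of Theorem~\ref{thm:topo}}\label{sec:topo}
Put $k=\dim_\C E^s\ge2$ and $S_n(x)=D_xf^n|_{E^s_x}$. Averaging the given metric with its image under the complex structure $J$, we may assume that it is Hermitian. The maps $S_n(x)$ are then complex-linear similarities. As in the codimension-one arguments of \cite{ghys,zhang}, we first construct a transverse affine structure for the unstable foliation.

\subsection{A transverse similarity structure}
\begin{lemma}\label{lem:confhol}
Local unstable holonomies between stable plaques are holomorphic and conformal.
\end{lemma}

\begin{proof}
By the $C^r$ section theorem \cite[Theorem~3.5]{hps}, the bundle $E^u$ is $C^1$ if, for some $n$,
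\[
 \|S_n(x)\|\,\|S_n(x)^{-1}\|\,\|(D_xf^n|_{E^u})^{-1}\|<1\qquad\text{for all }x.
\]
This holds because the product of the first two factors is $1$. So the holonomies are $C^1$. For $y\in W^u_{\mathrm{loc}}(x)$, their derivative $H_{x,y}\colon E^s_x\to E^s_y$ is continuous in $(x,y)$, equals the identity when $x=y$, and satisfies
\[
 H_{x,y}=S_n(f^{-n}y)\circ H_{f^{-n}x,f^{-n}y}\circ S_n(f^{-n}x)^{-1}.
\]
The quantities $\|H\|\|H^{-1}\|$ and $\|HJ-JH\|/\|H\|$ do not change when $H$ is composed with complex-linear similarities. Letting $n\to\infty$, we find that for $H_{x,y}$ they equal $1$ and $0$.
\end{proof}

The next lemma is a holomorphic form of the non-stationary linearization in \cite{sadovskaya}.

\begin{lemma}\label{lem:lin}
For each $x$ there is a conformal biholomorphism $\varphi_x\colon W^s(x)\to E^s_x$.
\end{lemma}

\begin{proof}
Choose holomorphic charts $\psi_x\colon W^s_{\mathrm{loc}}(x)\to E^s_x$ of uniform size, with uniformly bounded second derivatives, such that $\psi_x(x)=0$ and $D_x\psi_x=\id$. Put $\varphi^{(n)}=S_n(x)^{-1}\circ\psi_{f^nx}\circ f^n$. In these charts $f$ differs from $S_1$ by a quadratic term. Since $S_n(x)$ is a similarity, we get
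\[
 |\varphi^{(n+1)}(y)-\varphi^{(n)}(y)|\le C\,|\psi_{f^nx}(f^ny)|\,|\varphi^{(n)}(y)|,
\]
and $|\psi_{f^nx}(f^ny)|$ decays exponentially. Hence $\varphi^{(n)}$ converges locally uniformly to a holomorphic map $\varphi_x$, with $D_x\varphi_x=\id$ and $\varphi_{fx}\circ f=S_1(x)\circ\varphi_x$.

The maps $\varphi_x$ are uniformly bounded on local plaques. So they are injective on plaques of a fixed size, whose images contain balls of a fixed size. Equivariance then makes them bijective. Finally, the conformal distortion of $D_y\varphi^{(n)}$ equals that of $D_{f^ny}\psi_{f^nx}$, which tends to $1$.
\end{proof}

A conformal biholomorphism $h$ between domains of $\C^k$ is a similarity. Indeed, if $\omega$ is the standard K\"ahler form and $h^*\omega=c\,\omega$, then $dc\wedge\omega=0$, and $c$ is constant because $k\ge2$.

Project locally along unstable plaques onto a stable plaque, and compose with $\varphi_x$ and a unitary identification $E^s_x\cong\C^k$. By Lemmas~\ref{lem:confhol} and~\ref{lem:lin}, the resulting submersions differ locally by similarities. On the universal cover they give a $C^1$ developing map
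\[
 \delta\colon\wt X\longrightarrow\C^k.
\]
It is constant on unstable leaves, and equivariant for a homomorphism $\rho$ from $\pi_1(X)$ to the group of holomorphic similarities. On each stable leaf, $\delta$ is the composition of some $\varphi_x$ with a similarity. In particular, it maps each stable leaf bijectively onto $\C^k$.

\begin{lemma}\label{lem:product}
The space $\wt X$ is contractible, the fibers of $\delta$ are the unstable leaves, and $\rho$ embeds $\pi_1(X)$ in the isometry group of $\C^k$.
\end{lemma}

\begin{proof}
The components of a fiber $Z$ of $\delta$ are unstable leaves. The stable leaf of any $x\in\wt X$ meets $Z$ in exactly one point $r_Z(x)$. Locally $r_Z$ is given by stable holonomy, so it is continuous. Hence $Z=r_Z(\wt X)$ is connected, and is a single leaf. The continuous bijection $(\delta,r_Z)\colon\wt X\to\C^k\times Z$ is a homeomorphism by invariance of domain. Since unstable leaves are contractible, so is $\wt X$.

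If $\rho(\gamma)$ has a fixed point, then $\gamma$ preserves a lifted unstable leaf. The unstable leaves in $X$ are simply connected, so $\gamma=1$. It remains to note that a similarity without fixed points is an isometry.
\end{proof}

\subsection{The fundamental group}
\begin{lemma}\label{lem:growth}
The group $\pi_1(X)$ has polynomial growth.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:product}, the pullback by $\delta$ of the Euclidean metric descends to a metric on $E^s$. Extend it to a continuous metric on $X$ with $E^s\perp E^u$. Then $\delta$ is $1$-Lipschitz, and is an isometry on each stable leaf. Write $d^u$ for the distance within unstable leaves.

Consider the triples $(x,x',Z)$, where $Z$ is an unstable leaf of $\wt X$, $d(x,x')\le1$, and $|\delta(x)-\delta(Z)|\le1$. They form a compact set modulo $\pi_1(X)$. By the product structure, there is therefore a constant $C_0$ such that all of them satisfy
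\begin{equation}\label{eq:unit}
 d^u\bigl(r_Z(x),r_Z(x')\bigr)\le C_0.
\end{equation}

Fix $o\in\wt X$, its unstable leaf $Z$, and a lift $\wt f$ of $f$. For large $R$, choose $n=O(\log R)$ such that $\wt f^n$ contracts stable distances by a factor of at least $R$. Let $x$ be joined to $o$ by a path of length at most $R$. Every point of this path is within stable distance $R$ of $Z$. Its image under $\wt f^n$ thus stays within stable distance $1$ of $\wt f^nZ$, and has length $R^{O(1)}$. Cut this image into unit pieces and apply \eqref{eq:unit}. We find that $\wt f^n(B(o,R))$ lies in the $1$-neighborhood of the unstable ball of radius $R^{O(1)}$ about $\wt f^no$.

An unstable ball of large radius $T$ is contained in the image of a unit unstable ball under $\wt f^j$, with $j=O(\log T)$. This map is $T^{O(1)}$-Lipschitz, so the ball is covered by $T^{O(1)}$ unit balls. Hence $\wt f^n(B(o,R))$ has volume $R^{O(1)}$. The Jacobian of $\wt f^{-n}$ is also $R^{O(1)}$. So the volume of $B(o,R)$ grows polynomially, and so does $\pi_1(X)$.
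\end{proof}

By Gromov's theorem on groups of polynomial growth \cite{gromov}, $\pi_1(X)$ is virtually nilpotent. The real Zariski closure of $\rho(\pi_1(X))$ has finitely many components, and its Lie algebra $\mathfrak g\subset\mathfrak u(k)\ltimes\C^k$ is nilpotent. The linear parts of its elements form a nilpotent, hence abelian, subalgebra $\mathfrak t$ of $\mathfrak u(k)$. Therefore $[\mathfrak g,\mathfrak g]$ consists of translations lying in the span of $\mathfrak t\,\C^k$. The elements of $\mathfrak t$ are skew-Hermitian and act nilpotently on $[\mathfrak g,\mathfrak g]$, so they annihilate it. Their common kernel is orthogonal to $\mathfrak t\,\C^k$, and hence $[\mathfrak g,\mathfrak g]=0$.

Thus $\pi_1(X)$ has a free abelian subgroup of finite index. Since $\wt X$ is contractible, the corresponding cover is homotopy equivalent to a torus. This proves Theorem~\ref{thm:topo}.

\section{An example that is not a torus}\label{sec:example}
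The following standard construction shows that finite quotients occur in Theorem~\ref{thm:B} already in codimension two. Let $B\in\mathrm{SL}_n(\Z)$ be hyperbolic, with one-dimensional stable subspace. After passing to a power, assume that $B\equiv I\pmod 2$. Let $T$ be the $n$-th power of an elliptic curve, and let $\tau\in T$ be a point of order two. The involution
\[
 (x,y)\longmapsto(x+\tau,-y)
\]
acts freely on $T\times T$. It commutes with $B\times B$ because $B\tau=\tau$. So $B\times B$ induces a holomorphic Anosov diffeomorphism of the quotient $X$, with $\dim_\C E^s=2$, which is conformal on $E^s$ for the flat metric. The manifold $X$ has real dimension $4n$ and first Betti number $2n$, so it is not homotopy equivalent to a torus.

\begin{thebibliography}{RRT87}

\bibitem[All92]{allaire} G.~Allaire, \emph{Homogenization and two-scale convergence}, SIAM J. Math. Anal. \textbf{23} (1992), 1482--1518.

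\bibitem[AL89]{al} M.~Avellaneda and F.-H.~Lin, \emph{Un th\'eor\`eme de Liouville pour des \'equations elliptiques \`a coefficients p\'eriodiques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{309} (1989), 245--250.

\bibitem[Can04]{cantat} S.~Cantat, \emph{Diff\'eomorphismes holomorphes Anosov}, Comment. Math. Helv. \textbf{79} (2004), 779--797.

\bibitem[dlL92]{llave} R.~de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. \textbf{150} (1992), 289--320.

\bibitem[FKS13]{fks} D.~Fisher, B.~Kalinin, and R.~Spatzier, \emph{Global rigidity of higher rank Anosov actions on tori and nilmanifolds}, with an appendix by J.~F.~Davis, J. Amer. Math. Soc. \textbf{26} (2013), 167--198.

\bibitem[Fra69]{franks} J.~Franks, \emph{Anosov diffeomorphisms on tori}, Trans. Amer. Math. Soc. \textbf{145} (1969), 117--124.

\bibitem[Ghy95]{ghys} \'E.~Ghys, \emph{Holomorphic Anosov systems}, Invent. Math. \textbf{119} (1995), 585--614.

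\bibitem[Gog08]{gogolev} A.~Gogolev, \emph{Smooth conjugacy of Anosov diffeomorphisms on higher-dimensional tori}, J. Mod. Dyn. \textbf{2} (2008), 645--700.

\bibitem[Gro81]{gromov} M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{53} (1981), 53--73.

\bibitem[HPS77]{hps} M.~Hirsch, C.~Pugh, and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math., vol.~583, Springer, 1977.

\bibitem[HW69]{hw} W.-C.~Hsiang and C.~T.~C.~Wall, \emph{On homotopy tori II}, Bull. London Math. Soc. \textbf{1} (1969), 341--342.

\bibitem[Jou88]{journe} J.-L.~Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana \textbf{4} (1988), 187--193.

\bibitem[KS03]{ks} B.~Kalinin and V.~Sadovskaya, \emph{On local and global rigidity of quasi-conformal Anosov diffeomorphisms}, J. Inst. Math. Jussieu \textbf{2} (2003), 567--582.

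\bibitem[Man74]{manning} A.~Manning, \emph{There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. \textbf{96} (1974), 422--429.

\bibitem[RRT87]{rrt} J.~W.~Robbin, R.~C.~Rogers, and B.~Temple, \emph{On weak continuity and the Hodge decomposition}, Trans. Amer. Math. Soc. \textbf{303} (1987), 609--618.

\bibitem[RR88]{rr} J.-P.~Rosay and W.~Rudin, \emph{Holomorphic maps from $\C^n$ to $\C^n$}, Trans. Amer. Math. Soc. \textbf{310} (1988), 47--86.

\bibitem[Sad05]{sadovskaya} V.~Sadovskaya, \emph{On uniformly quasiconformal Anosov systems}, Math. Res. Lett. \textbf{12} (2005), 425--441.

\bibitem[Som75]{sommese} A.~J.~Sommese, \emph{Quaternionic manifolds}, Math. Ann. \textbf{212} (1975), 191--214.

\bibitem[XZ24]{xz} D.~Xu and J.~Zhang, \emph{On holomorphic partially hyperbolic systems}, arXiv:2401.04310.

\bibitem[Zha26a]{zhang_lip} J.~Zhang, \emph{Invariant complex structures for affine automorphisms: a cocycle viewpoint}, arXiv:2606.17794.

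\bibitem[Zha26b]{zhang} J.~Zhang, \emph{Codimension-one holomorphic Anosov diffeomorphisms}, arXiv:2609.37695.

\bibitem[Zha26c]{zhang_exp} J.~Zhang, \emph{Holomorphic expanding maps}, arXiv:2610.01525.

\end{thebibliography}

\end{document}
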